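\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\dist}[1]{\langle #1\rangle_p}

\begin{document}
\title{Larger gaps between sums of two squares}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Write $g(X)$ for the maximal distance between two neighbouring sums of two squares in $[1,X]$. We show that
$$g(X)\gg \frac{\ln X\,\ln\ln\ln X}{\sqrt{\ln\ln\ln\ln X}}$$
for all large $X$.

The previously published lower bounds are at most a constant multiple of $\ln X$.
\end{abstract}

\section{Introduction}

Arrange the natural numbers of the form $x^2+y^2$ with $x,y\in\Z$ into a sequence $\mathcal S=\{s_1<s_2<\ldots\}$, and put $g(X)=\max\limits_{s_{n+1}\le X}(s_{n+1}-s_n)$. P.\,Erd\H{o}s \cite{Erd} proved that $g(X)\gg\ln X/\sqrt{\ln\ln X}$, and I.\,Richards \cite{Rich} obtained $g(X)\ge(1/4-o(1))\ln X$. The constant $1/4$ was raised to $195/449$ by R.\,Dietmann and C.\,Elsholtz \cite{DiEl}, and then to $390/449$ by A.\,B.\,Kalmynin and S.\,V.\,Konyagin \cite{KK}. The latter result also appears in the joint paper of these four authors with J.\,Maynard \cite{DEKKM}; for other quadratic forms see that paper and the work of B.\,\.Zmija \cite{Zm}. In the opposite direction, R.\,P.\,Bambah and S.\,Chowla \cite{BaCh} showed that $g(X)\ll X^{1/4}$.

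In this article we improve the order of magnitude of the lower bound. Here and below $\ln_k$ is the $k$ times iterated logarithm.

\begin{theorem}\label{t1}
There is an absolute constant $c>0$ such that for all large $X$
\begin{equation}\label{main}
g(X)\ge c\,\frac{\ln X\,\ln_3X}{\sqrt{\ln_4X}}.
\end{equation}
Moreover, for every $x\ge0$ the interval $(x,x+X]$ has a subinterval of this length which is free of elements of $\mathcal S$.
\end{theorem}

The same estimate holds for binary quadratic forms of any fixed nonsquare discriminant, see Remark \ref{forms}.

\section{Main result}

We start from the construction of Richards \cite{Rich}, but use only the primes up to some point $z$.

\begin{proposition}\label{p1}
Let $Y$ be a large natural number and $Y/\ln Y\le z\le Y/2$. There are a natural number $P\le e^{3z}$ with no prime factors greater than $z$, an integer $a$ and a set $J\subset\{1,\ldots,Y\}$ with
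\[
|J|\ll\frac{Y}{\ln Y}\sqrt{\ln(Y/z)}
\]
such that $n+j\notin\mathcal S$ whenever $n\equiv a\pmod P$ and $j\in\{1,\ldots,Y\}\setminus J$.
\end{proposition}

\begin{proof}
Put $\beta_p=[\ln(4Y)/\ln p]$ and
\[
P=\prod_{\substack{p\le z\\ p\equiv3\pmod4}}p^{\beta_p+1}\le(4Y)^{2\pi(z)}\le e^{3z},
\]
and let $4a\equiv-1\pmod P$. Let $J$ consist of those $j\le Y$ for which no prime factor of $P$ has an odd exponent in $4j-1$. If $j\notin J$, then $p^k\parallel 4j-1$ for some $p\mid P$ and some odd $k\le\beta_p$. (As usual, $p^k\parallel n$ means that $p$ has exponent exactly $k$ in $n$.) Since $4(n+j)\equiv4j-1\pmod{p^{k+1}}$, we get $p^k\parallel n+j$, so $n+j\notin\mathcal S$.

Let $j\in J$. Some prime $p\equiv3\pmod4$ has an odd exponent in $4j-1$, and necessarily $p>z$. Thus $4j-1=pm$ with $m\le K=4Y/z$. As $K\le z$, the definition of $J$ gives $m\in\mathcal S$. By the theorems of Chebyshev and Mertens,
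\[
|J|\le\sum_{\substack{m\le K\\ m\in\mathcal S}}\pi\Big(\frac{4Y}m\Big)\ll\frac Y{\ln Y}\prod_{\substack{p\le K\\ p\equiv1\pmod4}}\Big(1-\frac1p\Big)^{-1}\ll\frac{Y\sqrt{\ln K}}{\ln Y}.\qedhere
\]
\end{proof}

In \cite{Rich,DiEl,KK} the remaining positions are treated by adding further primes to the modulus, which then has size exponential in $Y$. We keep the modulus small and look for a suitable term near the beginning of the progression $a+Pt$. A plan of this kind is used for gaps between primes in \cite{OAI}, where it is enough to make the remaining numbers composite. We need prime factors from a prescribed set, and obtain them by a different method. The Chinese remainder theorem provides such factors for about $\ln T/\ln_2T$ positions with $t\le T$. The next theorem gains a factor of order $\ln_3T$.

\begin{theorem}\label{t2}
Let $\mathfrak P$ be a set of primes with $|\mathfrak P\cap(Z,2Z]|\gg Z/\ln Z$ for large $Z$, and let $T$ be large in terms of $\mathfrak P$. Let $Y$ be a natural number with $\ln T\le Y\le\ln T\ln_2T$, let $P$ be a natural number with no prime factors greater than $Y$, and let $a\in\Z$. Suppose that $J\subset\{1,\ldots,Y\}$ and
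\[
|J|\le10^{-5}\,\frac{\ln T\,\ln_3T}{\ln_2T}.
\]
Then there is an integer $t\in[0,T]$ such that for each $j\in J$ we have $p\parallel a+Pt+j$ for some $p\in\mathfrak P$.
\end{theorem}

We shall assign sets of primes to blocks of positions without specifying which prime divides which number. This leaves many values of $t$, although the product of the primes may be far larger than $T$. To show that one more block can always be added, we remove the earlier conditions by shifts and the Cauchy--Schwarz inequality. This device comes from the $q$-analogue of van der Corput's method of D.\,R.\,Heath-Brown \cite{HB}. In the work of S.\,W.\,Graham and C.\,J.\,Ringrose \cite{GR} on quadratic nonresidues it also produces a triple logarithm.

Until Theorem \ref{t2} is proved we keep its notation, and all inequalities are asserted for large $T$. Put
\[
L=\ln_2T,\qquad d=\Big[\frac{\ln L}{100}\Big],\qquad N=2^d.
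\]
Then $L\le\ln Y\le L+\ln L$ and $200^d\le L^{0.06}$. For fixed $C>1$ the number $C^d$ exceeds any fixed power of $\ln L$.

For $A\subset\Z$ let $|A|_T=|A\cap[0,T]|$. Let $\dist x$ be the distance from $x$ to the nearest multiple of $p$. For a finite set $\cQ$ of primes greater than $Y$ put
\[
B(\cQ)=\{t\in\Z:\ \dist{Pt}\le Y\text{ for all }p\in\cQ\},\qquad E(\cQ)=\sum_{p\in\cQ}\ln\frac{2p}Y .
\]
For all natural $q$, real $x\ge0$ and integer $v$ we have
\begin{gather}
\big|\{u\in\Z\cap[0,x]:\ qu\in B(\cQ)\}\big|\ge e^{-E(\cQ)}([x]+1),\label{b1}\\
\big|\{t:\ \dist{v+Pt}\le(d+3)Y\text{ for all }p\in\cQ\}\big|_T\le(2d+7)^{|\cQ|}|B(\cQ)|_T.\label{b2}
\end{gather}
For (\ref{b1}), split the residues modulo each $p$ into at most $2p/Y$ blocks of at most $Y$ consecutive residues. Classify $u$ by the blocks containing $Pqu$, take the largest class, and subtract its least element from all its members. For (\ref{b2}), cover the permitted residues of $v+Pt$ by $2d+7$ such blocks. The same subtraction maps each class into $B(\cQ)\cap[0,T]$.

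Let $R$ be real, let $r$ be natural, and let $\cQ$ be a set of at most $Y$ primes greater than $Y$. We always write $Z=RY$, and call the triple $(R,r,\cQ)$ \emph{suitable} if
\begin{equation}\label{suit}
200^d\le\ln R\le L^2,\qquad Z^{100r}\le T,\qquad E(\cQ)\le\frac{r\ln R}{10}.
\end{equation}
In this case $r\le Y$, and $R^{1/N}$ exceeds any fixed power of $L$.

For a set of primes $\cP$ let $\Xi_\kappa(\cP)\subset\mathbb R/\Z$ consist of the sums $\sum_{p\in\cD}b_p/p^2$, where $\cD\subset\cP$, $|\cD|=\kappa$ and the $b_p$ are integers with $0<b_p<p^2$. We write $e(x)=e^{2\pi ix}$ and $\widehat\gamma(\xi)=\sum_y\gamma(y)e(\xi y)$. The following statement is a crude relative of the level-$d$ inequality of B.\,Green and M.\,Sawhney \cite{GS}. The freedom to choose both the measure and the primes allows a short proof.

\begin{proposition}\label{p2}
For every suitable triple there are a set $\cP\subset\mathfrak P\cap(Z,2Z]$, disjoint from $\cQ$ and with $|\cP|\ge Z/L^5$, and a probability measure $\gamma$ on $H=B(\cQ)\cap[0,T^{1/4}]$ such that
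\begin{equation}\label{level}
\sum_{\xi\in\Xi_\kappa(\cP)}|\widehat\gamma(\xi)|^2\le e^rR^{\kappa/4}\qquad(0\le\kappa\le r).
\end{equation}
\end{proposition}

\begin{proof}
The set $\mathfrak P\cap(Z,2Z]$ has $\gg Z/L^2$ elements, while $|\cQ|\le Z/R$. So it contains $[L^2]+1$ disjoint subsets $\cP_1,\cP_2,\ldots$ which avoid $\cQ$ and have at least $Z/L^5$ elements each. Suppose that (\ref{level}) fails for each of these subsets and every probability measure on $H$.

Let $\gamma_0$ be uniform on $H$. Given $\gamma_{\nu-1}$, choose $\kappa_\nu\le r$ with
\[
\sigma_\nu=\sum_{\xi\in\Xi_{\kappa_\nu}(\cP_\nu)}|\widehat\gamma_{\nu-1}(\xi)|^2>e^rR^{\kappa_\nu/4},
\]
and put
\[
f_\nu(y)=\sigma_\nu^{-1/2}\sum_{\xi\in\Xi_{\kappa_\nu}(\cP_\nu)}\overline{\widehat\gamma_{\nu-1}(\xi)}\,e(\xi y),\qquad
\tau_\nu=\sum_y\gamma_{\nu-1}(y)|f_\nu(y)|^2 .
\]
Since $\sum_y\gamma_{\nu-1}(y)f_\nu(y)=\sigma_\nu^{1/2}$, we have $\tau_\nu\ge\sigma_\nu$. The next probability measure is $\gamma_\nu=\gamma_{\nu-1}|f_\nu|^2/\tau_\nu$.

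Stop as soon as $\kappa_1+\ldots+\kappa_\nu\ge r$ or $\nu=[L^2]+1$. Then $\kappa_1+\ldots+\kappa_\nu\le2r$. In both cases, as $\ln R\le L^2$,
\begin{equation}\label{mass}
\frac1{|H|}\sum_{y\in H}|f_1(y)\cdots f_\nu(y)|^2=\tau_1\cdots\tau_\nu>R^{r/4}.
\end{equation}
The sets $\cP_i$ are disjoint, so $f_1\cdots f_\nu=\sum_\xi c_\xi e(\xi y)$ with $\sum|c_\xi|^2=1$. Here the $\xi$ are distinct modulo $1$ and have denominators at most $(2Z)^{4r}$. For frequencies which are $\delta$-spaced modulo $1$, the large sieve inequality \cite{MV} in its dual form states that
\[
\sum_{y=0}^{U-1}\Big|\sum_\xi c_\xi e(\xi y)\Big|^2\le(U+\delta^{-1})\sum_\xi|c_\xi|^2 .
\]
Take $U=[T^{1/4}]+1$ and $\delta^{-1}=(2Z)^{8r}\le U$. By (\ref{b1}), the left side of (\ref{mass}) is at most $2U/|H|\le2e^{E(\cQ)}\le2R^{r/10}$, a contradiction.
\end{proof}

Let $\cP$ be given by Proposition \ref{p2}. Put $M=|\cP|$, so that $Z/L^5\le M\le Z$, and $(M)_k=M(M-1)\cdots(M-k+1)$. Let $1\le\theta\le Y$. A \emph{system of weights of height $\theta$} with a finite index set $I$ is a family of functions $w_{\alpha,p}:\Z\to[0,\infty)$, where $\alpha\in I$ and $p\in\cP$, with the following properties:
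\begin{itemize}
\item $w_{\alpha,p}$ has period $p^2$ and mean value $1$;
\item $\sum_{\alpha\in I}w_{\alpha,p}(t)\le3\theta Z$ for all $p$ and $t$;
\item there is an integer $v'$ such that $w_{\alpha,p}(t)\ne0$ always implies $\dist{v'+Pt}\le Y$.
\end{itemize}
For such a system define
\[
V_I(t)=\E\prod_{\alpha\in I}w_{\alpha,p_\alpha}(t),\qquad W_I(t)=\E\prod_{\alpha\in I}\big(w_{\alpha,p_\alpha}(t)-1\big),
\]
where $\alpha\mapsto p_\alpha$ is a uniformly random injection of $I$ into $\cP$. Its restriction to a subset of $I$ is again uniformly random. Hence, for example,
\begin{equation}\label{VW}
V_I=\sum_{I'\subset I}W_{I'},\qquad\text{where }W_\varnothing=1 .
\end{equation}

We call a set $A\subset\Z$ \emph{$\cQ$-admissible} if it satisfies two conditions:
\begin{enumerate}
\item there is an integer $v$ with $\dist{v+Pt}\le Y$ for all $t\in A$ and $p\in\cQ$;
\item $A=A^{(1)}\cap\ldots\cap A^{(d)}$, where each $A^{(i)}$ has a period $q_i\le T^{1/4}$ all of whose prime factors lie in $\cQ$.
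\end{enumerate}
Our main estimate says that $W_I$ has a very small sum over an admissible set when $I$ is large.

\begin{proposition}\label{p3}
Let $(R,r,\cQ)$ be suitable and let $\cP$ be given by Proposition \ref{p2}. For every $\cQ$-admissible set $A$ and every system of weights of height $\theta$ with $|I|=k\le r/N$ we have
\begin{equation}\label{key}
\Big|\sum_{t\in A\cap[0,T]}W_I(t)\Big|\le e^{5r}(2d+7)^{|\cQ|}\,|B(\cQ)|_T\,\big(\theta R^{-1/(5N)}\big)^k .
\end{equation}
\end{proposition}

\begin{proof}
Write $W=W_I$. We use independent random shifts $h_0,\ldots,h_d$. The shift $h_0$ is the difference of two independent variables with distribution $\gamma$. For $1\le i\le d$ let $h_i=q_iu_i$, where $u_i$ is uniform on the integers $u\in[0,T^{1/4}]$ with $q_iu\in B(\cQ)$. The sum $h=h_0+\ldots+h_d$ satisfies $|h|\le(d+1)T^{1/2}$, and $\dist{Ph}\le(d+2)Y$ for $p\in\cQ$. As $|W|\le(3YZ)^r\le T^{0.03}$, we get
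\[
\sum_{t\in A\cap[0,T]}W(t)=\sum_{0\le t\le T}\E\,1_A(t+h)W(t+h)+O(dT^{0.53}).
\]
By (\ref{b1}) and (\ref{suit}), the right side of (\ref{key}) is at least $TR^{-2r}\ge T^{0.98}$, so the error term is less than half of it. Only the numbers $t$ counted in (\ref{b2}) contribute to the sum on the right. It is therefore enough to prove, for each fixed $t$, that
\begin{equation}\label{point}
|\E\,1_A(t+h)W(t+h)|\le e^{4r}\big(\theta R^{-1/(5N)}\big)^k .
\end{equation}

\emph{Removing the set $A$.} The factor $1_{A^{(i)}}(t+h)$ is bounded by $1$ and does not depend on $h_i$. Fix $h_0$ and apply the Cauchy--Schwarz inequality $d$ times, at the $i$th step discarding the factors that come from $A^{(i)}$ and duplicating the variable $h_i$. This is the usual box norm inequality, see \cite{BNS} or \cite[Appendix B]{GT}. Averaging over $h_0$ by H\"older's inequality, we obtain
\begin{equation}\label{box}
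|\E\,1_A(t+h)W(t+h)|^N\le\E\,\Delta,\qquad \Delta=\E_{h_0}\prod_{\omega\in\{0,1\}^d}W(h_0+x_\omega).
\end{equation}
Here $x_\omega=t+\sum_{i=1}^dh_i^{(\omega_i)}$, and $h_i^{(0)},h_i^{(1)}$ are independent copies of $h_i$.

\emph{Bad configurations.} Call $p\in\cP$ \emph{singular} if $\dist{P(x_\omega-x_{\omega'})}\le2Y$ for some $\omega\ne\omega'$. Call the configuration $(x_\omega)$ \emph{bad} if there are more than $N^2MR^{-1/2}$ singular primes, and \emph{good} otherwise.

Fix $\omega\ne\omega'$ and an index $i$ with $\omega_i\ne\omega_i'$, and condition on all the variables except $h_i^{(0)}$. The number $Pq_i$ is invertible modulo each $p\in\cP$, and a product of $r$ primes of $\cP$ is at most $T^{1/4}$. By the Chinese remainder theorem and (\ref{b1}), any $r$ given primes of $\cP$ all satisfy $\dist{P(x_\omega-x_{\omega'})}\le2Y$ with probability at most $2e^{E(\cQ)}(5/R)^r$. There are at most $M^r/r!$ sets of $r$ primes. If more than $MR^{-1/2}$ primes satisfy this inequality, then at least $(MR^{-1/2}/2)^r/r!$ such sets do, because $MR^{-1/2}\ge2r$. Markov's inequality and summation over $\omega,\omega'$ show that a configuration is bad with probability at most
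\begin{equation}\label{bad}
2N^2e^{E(\cQ)}(10R^{-1/2})^r\le R^{-r/4}.
\end{equation}

\emph{A generating function for $\Delta$.} Fix a configuration. Put $\beta=R^{1/(4N)}-1$ if it is good, and $\beta=1/N$ if it is bad. We claim that
\begin{equation}\label{Delta}
|\Delta|\le2e^{3r}(8\theta L^5/\beta)^{Nk}.
\end{equation}
Introduce complex variables $\zeta_{\omega,\alpha}$ and put
\[
\psi_{\omega,p}(x)=\sum_{\alpha\in I}\zeta_{\omega,\alpha}\big(w_{\alpha,p}(x+x_\omega)-1\big),\qquad
\varphi_p(x)=\prod_\omega\big(1+\psi_{\omega,p}(x)\big).
\]
Then $(M)_k^N\Delta$ is the coefficient of the monomial $\prod_{\omega,\alpha}\zeta_{\omega,\alpha}$ in $\E_{h_0}\prod_{p\in\cP}\varphi_p(h_0)$. Let $\mu_p$ be the mean value of $\varphi_p(x)$ over $x$ modulo $p^2$. As a polynomial in the $\zeta_{\omega,\alpha}$, the difference $\varphi_p-\mu_p$ has no constant term. Our monomial has degree $Nk\le r$, so it has the same coefficient in
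\[
G=\sum_{\substack{\cD\subset\cP\\ |\cD|\le r}}\ \prod_{p\in\cP\setminus\cD}\mu_p\cdot\E_{h_0}\prod_{p\in\cD}\big(\varphi_p(h_0)-\mu_p\big).
\]

We estimate $G$ when all $|\zeta_{\omega,\alpha}|$ are equal to $\rho=\beta/(4\theta Z)$. In this case
\begin{equation}\label{psi}
|\psi_{\omega,p}(x)|\le\rho\Big(k+\sum_{\alpha\in I}w_{\alpha,p}(x+x_\omega)\Big)\le\beta,
\end{equation}
and the mean value of $|\psi_{\omega,p}|$ is at most $2k\rho$. Since $|\varphi_p-1|\le(1+\beta)^{N-1}\sum_\omega|\psi_{\omega,p}|$, the mean value of $|\varphi_p-1|$ is at most
\[
\eta=N\beta(1+\beta)^{N-1}\frac k{2Z}.
\]
We have $\eta\le NR^{1/4}k/Z$ in the good case and $\eta\le2k/Z$ in the bad case. As $k/Z\le1/R$, in both cases $\eta\le R^{-1/2}$.

Next we check that
\begin{equation}\label{mu}
\sum_{p\in\cP}|\mu_p-1|\le2k .
\end{equation}
Always $|\mu_p-1|\le\eta$, and this suffices in the bad case. Let the configuration be good and let $p$ be nonsingular. The functions $\sum_\alpha w_{\alpha,p}(x+x_\omega)$ for different $\omega$ then have disjoint supports. So by (\ref{psi}) the mean value of $|\psi_{\omega,p}\psi_{\omega',p}|$ is at most $3k^2\rho^2$ for $\omega\ne\omega'$. Each $\psi_{\omega,p}$ has mean value zero, and
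\[
\Big|\varphi_p-1-\sum_\omega\psi_{\omega,p}\Big|\le(1+\beta)^{N-2}\sum_{\omega\ne\omega'}|\psi_{\omega,p}\psi_{\omega',p}|.
\]
Hence $|\mu_p-1|\le N^2R^{1/4}k^2/Z^2$. Adding the singular primes, we bound the sum in (\ref{mu}) by
\[
MN^2R^{1/4}k^2/Z^2+N^2MR^{-1/2}\eta\le\big(N^2R^{-3/4}+N^3R^{-1/4}\big)k\le2k,
\]
as required.

The function $\varphi_p-\mu_p$ is a linear combination of the characters $e(bx/p^2)$ with $0<b<p^2$, and its coefficients are at most $\eta$ in absolute value. Also $\E\,e(\xi h_0)=|\widehat\gamma(\xi)|^2$. Thus (\ref{mu}) and (\ref{level}) give
\[
|G|\le e^{2k}\sum_{\kappa=0}^r\eta^\kappa\sum_{\xi\in\Xi_\kappa(\cP)}|\widehat\gamma(\xi)|^2\le e^{3r}\sum_{\kappa=0}^rR^{-\kappa/4}\le2e^{3r}.
\]
By Cauchy's estimate for coefficients, $(M)_k^N|\Delta|\le2e^{3r}\rho^{-Nk}$. Since $(M)_k\ge(M/2)^k$ and $M\ge Z/L^5$, this proves (\ref{Delta}).

Finally, (\ref{bad}), (\ref{Delta}) and the inequality $k\le r$ yield
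\[
\E|\Delta|\le2e^{3r}(8\theta L^5)^{Nk}\big(2^{Nk}R^{-k/4}+N^{Nk}R^{-r/4}\big)\le4e^{3r}\big(\theta L^6R^{-1/(4N)}\big)^{Nk}.
\]
As $L^6\le R^{1/(20N)}$, the estimate (\ref{point}) now follows from (\ref{box}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Put
\[
r_0=\Big[\frac{\ln T}{200L}\Big],\qquad m=[r_0/8^d],\qquad\Lambda=\exp\big(r_0(\ln L)^2\big).
\]
Then $|J|\le dr_0$ and $e^{5r_0}(2d+7)^{|J|}\le\Lambda$. For $I\subset J$ and a set $\cD$ of $|I|$ primes, let $C(I,\cD)$ be the set of $t\in\Z$ for which there is a bijection $j\mapsto p_j$ of $I$ onto $\cD$ with $p_j\parallel a+Pt+j$ for all $j\in I$.

We construct, one pair at a time, disjoint sets $I_1,I_2,\ldots\subset J$ and disjoint sets $\cD_1,\cD_2,\ldots\subset\mathfrak P\cap(Y,Y^2]$ with $m/2\le|I_i|=|\cD_i|\le m$. After $\nu$ steps we put
\[
\cQ_\nu=\bigcup_{i\le\nu}\cD_i,\qquad A_\nu=\bigcap_{i\le\nu}C(I_i,\cD_i),\qquad\ln R_\nu=200^d+\frac{10E(\cQ_\nu)}{r_0},
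\]
and require that
\begin{equation}\label{ind}
\ln R_\nu\le200^de^{20|\cQ_\nu|/r_0},\qquad|A_\nu|_T\ge\Lambda^{-2\nu}|B(\cQ_\nu)|_T .
\end{equation}
This is true for $\nu=0$, when $\cQ_0=\varnothing$ and $A_0=\Z$. Suppose that $\nu$ steps have been made, and write $\cQ=\cQ_\nu$ and $A=A_\nu$. Note that $|A|_T>0$ by (\ref{ind}). Since $|\cQ|\le|J|\le dr_0$, we also have
\begin{equation}\label{Rsmall}
\ln R_\nu\le e^{26d}\le\sqrt L .
\end{equation}

The sets $A$ and $B(\cQ)$ are $\cQ$-admissible. Indeed, the first condition holds with $v=a$ and $v=0$ respectively. For the second, collect the sets $\cD_i$ into groups, closing a group as soon as it has at least $r_0$ primes. There are at most $d$ groups, each with at most $2r_0$ primes. The conditions that come from one group are periodic modulo the product of the squares of its primes, and this product is at most $Y^{8r_0}\le T^{1/4}$. If there are fewer than $d$ groups, we take the remaining sets $A^{(i)}$ to be $\Z$.

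Further, $\nu\le2dr_0/m\le4d\,8^d$, whence $\Lambda^{2\nu+1}\le\exp(80^dm)$. So for any suitable triple $(R,r,\cQ)$ with $r\le r_0$, Proposition \ref{p3} and (\ref{ind}) give
\begin{equation}\label{rel}
\Big|\sum_{t\in A\cap[0,T]}W_I(t)\Big|\le\exp(80^dm)\big(\theta R^{-1/(5N)}\big)^{|I|}|A|_T\qquad(|I|\le r/N).
\end{equation}
We shall apply this to the weights
\begin{equation}\label{w}
w_{j,p}(t)=\begin{cases}p^2/(p-1)&\text{if }p\parallel a+Pt+j,\\0&\text{otherwise.}\end{cases}
\end{equation}

\emph{Adding a block.} Suppose that $J\setminus(I_1\cup\ldots\cup I_\nu)$ contains a set $J'$ of $m$ elements. By (\ref{Rsmall}) and the definition of $R_\nu$, the triple $(R_\nu,r_0,\cQ)$ is suitable and $2Z\le Y^2$. Take the corresponding set $\cP$. A prime $p>Y$ divides at most one of the numbers $a+Pt+j$ with $j\in J$. Hence (\ref{w}) with $j\in J'$ is a system of weights of height $1$.

Consider the identity
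\[
1=\sum_{I\subset J'}\ \prod_{j\in I}y_j\prod_{j\in J'\setminus I}(1-y_j).
\]
If $|I|\ge m/2$, expand the second product. Otherwise write $y_j=1+(y_j-1)$ and expand the first. This represents $1$ as a sum of at most $2^{3m/2}\le3^m$ terms of the form $\pm\prod_{j\in I}y_j$ or $\pm\prod_{j\in I}(y_j-1)$, always with $|I|\ge m/2$. Substitute $y_j=w_{j,p_j}(t)$, average over injections of $J'$ into $\cP$, and sum over $t\in A\cap[0,T]$. The total is $|A|_T$. By (\ref{rel}), each term of the second kind contributes at most
\[
\exp(80^dm-100^dm/10)|A|_T<3^{-m}|A|_T
\]
in absolute value. So there is $I\subset J'$ with $k=|I|\ge m/2$ and $\sum_{t\in A\cap[0,T]}V_I(t)\ge3^{-m}|A|_T$. For given $t$, an injection which contributes to $V_I(t)$ is determined by its image. Therefore
\begin{equation}\label{lower}
\sum_{\cD\subset\cP,\ |\cD|=k}|A\cap C(I,\cD)|_T\ge\frac{(M)_k}{3^m(3Z)^k}\,|A|_T .
\end{equation}

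Now take another system with $k$ indices, in which every $w_{\alpha,p}(t)$ equals $p/(2Y+1)$ if $\dist{Pt}\le Y$ and vanishes otherwise. It has height $1$ because $k\le Y$. Apply (\ref{VW}) and Proposition \ref{p3} to the admissible set $B(\cQ)$. We find that the sum of the corresponding function $V_I$ over $B(\cQ)\cap[0,T]$ is at most $2^k\Lambda|B(\cQ)|_T$. As $p/(2Y+1)\ge Z/(3Y)$, it follows that
\begin{equation}\label{upper}
\sum_{\cD\subset\cP,\ |\cD|=k}|B(\cQ\cup\cD)|_T\le\frac{(M)_k}{k!}\Big(\frac{6Y}Z\Big)^k\Lambda\,|B(\cQ)|_T .
\end{equation}
Comparing (\ref{lower}) with (\ref{upper}), we get a set $\cD$ for which
\[
\frac{|A\cap C(I,\cD)|_T}{|B(\cQ\cup\cD)|_T}\ge\frac{k!}{3^m(18Y)^k\Lambda}\cdot\frac{|A|_T}{|B(\cQ)|_T}\ge\Lambda^{-2\nu-2}.
\]
Here we used $k!\ge(k/e)^k$, $18eY/k\le L^3$ and $(3L^3)^m\le\Lambda$.

Put $I_{\nu+1}=I$ and $\cD_{\nu+1}=\cD$. Each $p\in\cD$ has $\ln(2p/Y)\le2\ln R_\nu$, so $\ln R_{\nu+1}\le(1+20k/r_0)\ln R_\nu$. Thus (\ref{ind}) holds for $\nu+1$.

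\emph{The last positions.} The process ends when the set $J''=J\setminus(I_1\cup\ldots\cup I_\nu)$ has fewer than $m$ elements. We treat all of them at once, by an analytic version of the leading monomial argument behind N.\,Alon's Combinatorial Nullstellensatz \cite{Al}.

Take $R=Y^{15N}$ and $r=2Nm\le r_0$. The triple $(R,r,\cQ)$ is suitable. Indeed, $L\le\ln R\le L^2$, and
\[
100r\ln Z\le6400N^2mL\le\ln T,\qquad r\ln R\ge2^{-d}r_0L\ge r_0\sqrt L\ge10E(\cQ),
\]
where the last inequality follows from (\ref{Rsmall}). Take the corresponding set $\cP$. Let $\Omega=J''\times\{1,\ldots,m+1\}$, and put $w_{(j,i),p}=w_{j,p}$ with $w_{j,p}$ as in (\ref{w}). Every $I\subset\Omega$ with $|I|\le2m$ gives a system of height $Y$. By (\ref{rel}), the sum $\sigma(I)=\sum_{t\in A\cap[0,T]}W_I(t)$ satisfies
\[
|\sigma(I)|\,Y^{|I|}\le\exp(80^dm)\,Y^{-|I|}\,|A|_T .
\]

Among these sets choose $I$ with the largest value of $|\sigma(I)|Y^{|I|}$. As $\sigma(\varnothing)=|A|_T>0$ and $80^d<\ln Y$, we have $\sigma(I)\ne0$ and $|I|\le m$. So there is a set $I'\subset\Omega\setminus I$ which contains exactly one pair $(j,i)$ for each $j\in J''$. Since $|I\cup I'|\le2m$ and $m\le Y/2$, the choice of $I$ gives
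\[
\sum_{\varnothing\ne I''\subset I'}|\sigma(I\cup I'')|\le\big((1+1/Y)^m-1\big)|\sigma(I)|<|\sigma(I)| .
\]
Consequently
\[
0\ne\sum_{I''\subset I'}\sigma(I\cup I'')=\sum_{t\in A\cap[0,T]}\E\prod_{\alpha\in I}\big(w_{\alpha,p_\alpha}(t)-1\big)\prod_{\alpha\in I'}w_{\alpha,p_\alpha}(t),
\]
where the average is over injections of $I\cup I'$ into $\cP$. Hence the last product is nonzero for some $t\in A\cap[0,T]$ and some injection. For this $t$ and each $j\in J''$ there is $p\in\cP$ with $p\parallel a+Pt+j$. The other elements of $J$ have the required prime factors because $t\in A$.
\end{proof}

It remains to put Proposition \ref{p1} and Theorem \ref{t2} together.

\begin{proof}[Proof of Theorem \ref{t1}]
Let $c>0$ be small, and put
\[
T=X^{1/2},\qquad z=\frac{\ln X}{10},\qquad Y=\Big[\frac{2c\ln X\,\ln_3X}{\sqrt{\ln_4X}}\Big].
\]
For large $X$ we have $\ln T\le Y\le\ln T\ln_2T$, $2\le Y/z\le\ln Y$ and $\ln(Y/z)\le\ln_4X$. Proposition \ref{p1} gives a modulus $P\le X^{0.3}$, an integer $a$, which we may take in $(x,x+P]$, and a set $J$ with
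\[
|J|\ll c\,\frac{\ln X\,\ln_3X}{\ln_2X}.
\]
The implied constant is absolute. So if $c$ is small enough, Theorem \ref{t2} applies with $\mathfrak P$ the set of primes $p\equiv3\pmod4$.

Let $t$ be the integer it provides, and let $n=a+Pt$. Then $n+j\notin\mathcal S$ for $j\in J$ by Theorem \ref{t2}, and for all other $j\in\{1,\ldots,Y\}$ by Proposition \ref{p1}. Moreover,
\[
x<n<n+Y\le x+P(T+1)+Y\le x+X/2 .
\]
This proves the second assertion of the theorem. For the first, take $x=0$. Since $1\in\mathcal S$ and the interval $(X/2,X]$ contains a square, we get $g(X)>Y$.
\end{proof}

\begin{remark}\label{forms}
Let $D\equiv0,1\pmod4$ be a fixed nonsquare, and let $\chi=\left(\frac D\cdot\right)$. Theorem \ref{t1} remains true, with $c$ depending on $D$, for the natural numbers represented by at least one integral binary quadratic form of discriminant $D$. Indeed, every prime with $\chi(p)=-1$ has an even exponent in such a number \cite[Lemma 7]{DEKKM}. Use these primes instead of the primes $p\equiv3\pmod4$, and fix $1\le v\le|D|$ with $\chi(v)=-1$. In the proof of Proposition \ref{p1} replace $4j-1$ by $|D|j+v$, the bound $4Y$ by $|D|(Y+1)$, and the congruence for $a$ by $|D|a\equiv v\pmod P$. The sum of $1/m$ over the possible cofactors $m\le K$ is still $O_D(\sqrt{\ln K})$, and the rest of the argument is unchanged.
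\end{remark}

\begin{remark}
Heuristic models suggest that $g(X)$ has order $(\ln X)^{3/2}$, see \cite{KK}. Theorem \ref{t1} is far from this, and we have not been able to prove that $g(X)\gg(\ln X)^{1+\delta}$ for some $\delta>0$. Our argument loses a factor exponential in $d$ in two places: in the Cauchy--Schwarz step (\ref{box}) and in the growth of $\ln R_\nu$ in (\ref{ind}). Each of these losses restricts it to $d\ll\ln_3T$.
\end{remark}

\end{document}
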